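\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\real}{\mathbb{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title{UNIQUENESS OF RAPIDLY ROTATING STARS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rotating star is a steady, compactly supported solution of the Euler--Poisson system. Auchmuty and Beals constructed such stars in 1971 by minimizing the energy for a given mass and a given distribution of angular momentum. We take up the question whether the minimizer is unique, with no restriction on the speed of rotation. For $p=C\rho^\gamma$, $4/3<\gamma<2$, we prove that {\it it is unique and nondegenerate for an open and dense set of distributions, and that it is not unique for some smooth, increasing distributions}. Generic uniqueness also holds for all $\gamma\ge2$. For $6/5<\gamma\le5/3$, $\gamma\neq4/3$, and a generic rotation law, we prove that the global connected set of stars found by Strauss and Wu is a single $C^1$ curve without branch points. The key tool is a unique continuation argument at the equator of the star.
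\end{abstract}

\maketitle

\section{Introduction}

We consider a mass $M$ of gas that is held together by its own gravity and rotates steadily about an axis. In an inviscid axisymmetric flow each particle keeps its angular momentum. So the natural data for a star are its mass and the way in which angular momentum is distributed over that mass. This paper asks to what extent these data determine the star.

Without rotation the answer is known: the state of least energy is unique (Lieb and Yau \cite{LY}; see also Chen \cite{Ch}). For slow rotation the implicit function theorem gives a locally unique curve of stars, as in the work of Lichtenstein \cite{Li}, Heilig \cite{He}, Jang and Makino \cite{JM}, and Strauss and Wu \cite{SW1}. Jang and Seok \cite{JS} proved uniqueness for widely separated binary stars. All these rotating solutions are perturbations of spheres.

For rapid rotation there are two constructions. Auchmuty and Beals \cite{AB} showed that the energy has a minimizer however large the angular momentum is, and Caffarelli and Friedman \cite{CF} studied its shape. To our knowledge it has remained open whether the minimizer is unique. Its uniqueness is a hypothesis in the nonlinear stability theorem of Luo and Smoller \cite{LS}, and without it the variational method does not give stars that depend continuously on the data. Strauss and Wu \cite{SW2} used degree theory instead, and obtained an unbounded connected set $\K{}$ of stars of fixed mass that contains the non-rotating one; see also the survey \cite{Wu}. Degree theory does not tell whether this set is a curve, or even whether it is path connected. We answer both questions for generic data, and we show that uniqueness can fail for exceptional data.

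Now we state the problem. Write $r=\sqrt{x_1^2+x_2^2}$ and $z=x_3$. Let $n=1/(\gamma-1)$, and normalize the pressure as $p=\rho^\gamma/(n+1)$. The enthalpy is then $\rho^{1/n}$, and its inverse is $f(u)=u_+^n$. For an axisymmetric function $g$ we put
$$
Gg=\frac1{|\cdot|}*g,\qquad m_g(s)=\int_{r\le s}g\,dx .
$$
The square of the angular momentum per unit mass, on the cylinder that encloses the mass $m$, is prescribed to be $\kappa^2L(m)$. The constant $\kappa\ge0$ is proportional to the total angular momentum. We fix $\nu>1$ and take
$$
L(m)=m^\nu\ell(m),\qquad \ell\in\cL=\{\ell\in C^1[0,M]\ |\ \ell>0\}.
$$
The value $\nu=2$ corresponds to a finite, nonzero angular velocity at the center of a spheroidal star. The set $\cL$ carries the $C^1$ topology. A subset is {\it residual} if it contains a countable intersection of open dense sets.

By a {\it solution} we mean a triple $(\rho,\kappa,\lambda)$, where $\rho$ is continuous, compactly supported, axisymmetric, even in $z$, has mass $M$, and satisfies
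\begin{equation}\label{main}
\rho=f(u)\ \text{ in }\real^3,\qquad u=G\rho+\kappa^2J_\ell[\rho]+\lambda ,
\end{equation}
with
$$
J_\ell[\rho](r)=-\int_r^\infty L(m_\rho(s))\,s^{-3}\,ds .
$$
This is the formulation of \cite[Section 6]{SW2}. A solution is {\it nondegenerate} if the linearization of \eqref{main} at fixed $M$ and $\kappa$ is invertible (see Section \ref{sec:lin}). The energy is
\begin{equation}\label{energy}
E(\rho)=\frac n{n+1}\int\rho^\gamma\,dx-\frac12\int\rho\,G\rho\,dx+\kappa^2T_\ell(\rho),
\end{equation}
where
$$
T_\ell(\rho)=\frac12\int\frac{\rho\,L(m_\rho(r))}{r^2}\,dx=\frac12\int_0^M\frac{m^\nu\ell(m)}{r_\rho(m)^2}\,dm
$$
and $r_\rho$ is the generalized inverse of $m_\rho$. For $\gamma>\frac43$, $E$ attains its minimum among nonnegative axisymmetric densities of mass $M$ \cite{AB}. By the strict rearrangement inequality \cite[Theorem 3.9]{LL}, applied on pairs of vertical lines, every minimizer has a vertical translate that is even in $z$ and nonincreasing in $|z|$. The word {\it minimizer} always refers to that translate.

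\begin{theorem}\label{thm:unique}
Let $\gamma>\frac43$ and $M>0$.
\begin{enumerate}[(a)]
\item For each $\kappa>0$, the minimizer is unique for a residual set of $\ell\in\cL$.
\item Let $\gamma<2$. For each $\kappa>0$, the set of $\ell$ for which the minimizer is unique and nondegenerate is open and dense in $\cL$.
\item Let $\gamma<2$. For each $\ell$ in a residual set there is an open subset of $(0,\infty)$, of full measure, on which the minimizer is unique and is a $C^1$ function of $\kappa$.
\end{enumerate}
\end{theorem}

The exceptional data cannot be removed, even if Rayleigh's stability condition $L'>0$ is imposed.

\begin{theorem}\label{thm:nonunique}
Let $\frac43<\gamma<2$, $M>0$ and $\nu=2$. For every sufficiently large $\kappa$ there is a $C^\infty$ function $\ell\in\cL$, with $L'>0$ on $(0,M]$, for which $E$ has at least two minimizers.
\end{theorem}

Our third result concerns all solutions, whether or not they minimize the energy. Let $\cS(\ell)$ be the set of solutions with $\kappa\ge0$, with the topology of $(L^1\cap L^\infty)\times\real^2$.

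\begin{theorem}\label{thm:curve}
Let $\frac65<\gamma\le\frac53$, $\gamma\ne\frac43$, $M>0$ and $\nu=2$. For a residual set of $\ell\in\cL$ the following statements hold.
\begin{itemize}
\item $\cS(\ell)$ is a one-dimensional $C^1$ manifold. Its only boundary point is the non-rotating star.
\item The component of the non-rotating star is a simple curve $(\rho_\tau,\kappa_\tau,\lambda_\tau)$, $0\le\tau<\infty$, and
$$
\max\rho_\tau+\operatorname{diam}(\operatorname{supp}\rho_\tau)\to\infty\quad\text{as }\tau\to\infty .
$$
\item In a regular parametrization, a star on this curve is degenerate if and only if $d\kappa_\tau/d\tau=0$.
\end{itemize}
\end{theorem}

The last statement says that the linearized operator is singular only where the angular momentum is stationary. See Lin and Wang \cite{LW} for the role of turning points in the stability of rotating stars. Theorem \ref{thm:omega} below gives the same conclusions when the angular velocity is prescribed.

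We do not decide whether a particular rotation law is generic. However, polynomials $\ell$ are dense in the open set of Theorem \ref{thm:unique}(b). The range $\frac53<\gamma<2$ in Theorem \ref{thm:curve} remains open, because there we lack the smoothness required by Sard's theorem.

Next we describe the method. Two standard ideas are available. The minimal energy is a concave function of $\ell$, so it is differentiable at most points, as in the work of Ma\~n\'e \cite{Ma}. And degeneracies can be removed by transversality, as in Uhlenbeck \cite{Uh}, Saut and Temam \cite{ST} and Henry \cite{Hen}. The obstacle is that $\ell$ is a function of one variable while $\rho$ is a function of two. Varying $\ell$ only detects the column density $\int\rho\,dz$. So these ideas cannot separate two stars with the same column density, and they cannot remove a null vector whose column density is zero.

We overcome this in two steps. First, if $\ell$ is rough, then the centrifugal potential is less smooth than the gravitational one. For this reason, two stars with the same $\int f(u)\,dz$ must also have the same $\int f'(u)\,dz$. Second, these two integrals together determine the star. Indeed, near the equator they force the difference of the two potentials to vanish to infinite order. Both steps are in Section \ref{sec:edge}. Roughness is only a tool, since the properties that we deduce from it are open.

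For Theorem \ref{thm:nonunique} we compute the limit of the energy as $\kappa\to\infty$, in which the gas collects in thin rings. We show that the minimizer has to jump when a single ring ceases to be optimal. A competition between different shapes with the same angular momentum distribution was found numerically, for incompressible fluids, by Marcus, Press and Teukolsky \cite{MPT}.

We close the introduction by recalling why \eqref{main} describes a star. Define $\omega(r)$ by $r^4\omega^2=L(m_\rho(r))$ and let $v=\kappa\omega(r)(-x_2,x_1,0)$. Then $\nabla\cdot(\rho v)=0$ and $v\cdot\nabla v=-\kappa^2\nabla J_\ell[\rho]$. Where $\rho>0$ we have $\nabla p=\rho\nabla u$. Hence $\rho\,v\cdot\nabla v+\nabla p=\rho\nabla G\rho$, which is the steady Euler--Poisson system.

\section{Properties of Solutions}\label{sec:prop}

We assume $\frac65<\gamma<2$, that is, $1<n<5$, everywhere except in the last part of Section \ref{sec:unique}. Let $\beta=\min(n-1,\frac12)$, so that $f\in C^{1,\beta}_{loc}(\real)$. We set $f''(u)=0$ for $u\le0$, and note that $f''$ is locally integrable. For a solution we write $U=G\rho$ and $J=J_\ell[\rho]$. Since $m_\rho(s)\le C\min(s^2,1)$ and $\nu>1$, the function $J$ is continuous and nonpositive.

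\begin{lemma}\label{lem:basic}
Let $(\rho,\kappa,\lambda)$ be a solution supported in $\overline{B_R}$. Then
\begin{equation}\label{mono}
-U_z\ge cz\quad\text{in }B_R\cap\{z\ge0\},
\end{equation}
where $c>0$ depends only on $M$ and $R$. Locally in $\{r>0\}$ we have $J\in C^2$, $m_\rho\in C^{2,\beta}$ and $U\in C^{3,\beta}$.
\end{lemma}

\begin{proof}
Monotonicity in $z$ goes back to Lichtenstein. We prove it by moving planes. Let $x^t$ be the reflection of $x$ in the plane $z=t$. On $\{z>t\}$ we have
$$
D_t(x):=U(x)-U(x^t)=\int_{y_3>t}K_t(x,y)\,(\rho(y)-\rho(y^t))\,dy,
$$
where $K_t=|x-y|^{-1}-|x^t-y|^{-1}>0$. Let $H_t$ be the part of $\operatorname{supp}\rho\cap\{z>t\}$ where $D_t>0$. By \eqref{main}, $\rho(y)-\rho(y^t)\le CD_t(y)1_{H_t}(y)$. Thus $\sup(D_t)_+\le C|H_t|^{2/3}\sup(D_t)_+$, and $D_t\le0$ whenever $|H_t|$ is small. This is the case for large $t$.

If $D_t\le0$ for some $t>0$, then $\rho(y)\le\rho(y^t)$ on $\{z>t\}$. Equality cannot hold everywhere, because $\rho$ is even and compactly supported. So $D_t<0$, and $|H_{t'}|$ is small for $t'$ near $t$. It follows that $D_t\le0$ for all $t>0$, whence $\rho_z\le0$ for $z>0$. Since $K_0(x,y)\ge c\,z\,y_3$ on bounded sets,
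$$
-U_z(x)=\int_{y_3>0}K_0(x,y)\,|\rho_z(y)|\,dy\ge cz\int_{y_3>0}y_3|\rho_z|\,dy=\tfrac12cMz .
$$

For the regularity in $\{r>0\}$, note that $m_\rho\in C^1$ gives $J\in C^2$. Then \eqref{main} and the Schauder estimates give successively $\rho\in C^1$, $U\in C^2$, $\rho\in C^{1,\beta}$ and $U\in C^{3,\beta}$.
\end{proof}

Let $\cS_N(\ell)$ be the set of solutions with $\kappa\ge0$, $\rho\le N$ and $\operatorname{supp}\rho\subset\overline{B_N}$. The next lemma follows the estimates in \cite[Section 6]{SW2}.

\begin{lemma}\label{lem:compact}
Every solution has $\lambda<0$. If $\ell_j\to\ell$ in $\cL$, then any sequence of solutions in $\cS_N(\ell_j)$ has a subsequence that converges to an element of $\cS_N(\ell)$.
\end{lemma}

\begin{proof}
Consider a solution in $\cS_N(\ell)$. At a point with $z=0$ and $r>N$ we have
$$
0\ge u\ge\frac M{r+N}-\frac{\kappa^2L(M)}{2r^2}+\lambda .
$$
Taking $r$ large gives $\lambda<0$. Now let $\rho(x)>0$ and $r(y)=2N$. The inequality $u(x)>0$ gives $\lambda\ge-\max U$. The inequality $u(y)\le u(x)$ gives $\frac38\kappa^2L(M)N^{-2}\le\max U$. So $\kappa$ and $\lambda$ are bounded along the sequence. The functions $U$ and $J$ are bounded and equicontinuous, and we can pass to the limit in \eqref{main}.
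\end{proof}

\begin{lemma}\label{lem:min}
Let $1<n<3$. Every minimizer is a solution. If $(\ell_j,\kappa_j)\to(\ell,\kappa)$ in $\cL\times(0,\infty)$, then the corresponding minimizers lie in $\cS_N(\ell_j)$ for a fixed $N$, and their limit points are minimizers for $(\ell,\kappa)$.
\end{lemma}

\begin{proof}
All constants below are uniform in $j$. Variations supported away from the axis give the Euler--Lagrange equation \eqref{main} almost everywhere, as in \cite{AB}. Since $\rho\in L^1$ and $-Cr^{-2}\le J\le0$, we have $\lambda\le0$ and $\rho\le U^n$. Because $n<3$, repeated use of the Hardy--Littlewood--Sobolev inequality shows that $\rho$ is bounded. Then $\|U\|_\infty\le C\|\rho\|_\infty^{1/3}$ gives $\|\rho\|_\infty\le C$.

We claim that for each $c>0$ the set $\{U\ge c\}$ is uniformly bounded. Indeed, if $U(x)\ge c$, then a ball of fixed radius about $x$ contains a fixed amount of mass. If $|x|$ were large, axisymmetry and monotonicity in $|z|$ would produce too many disjoint balls with at least that mass.

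Dilating a fixed density shows that $\min E\le-c$, so $\max U\ge c$. Hence a fixed ball contains a fixed amount of mass, and $U\ge c/|x|$ for $|x|\ge1$. It follows that $\rho\ge c|x|^{-n}$ on the set where $r\ge|z|$ and $C\le|x|\le c/|\lambda|$. Since $n<3$ and the mass is $M$, we get $\lambda\le-c$. On the support of $\rho$ we have $U\ge|\lambda|$, so the supports are uniformly bounded. The last assertion follows by passing to the limit in $E(\rho_j)\le E(\tilde\rho)$ for a fixed competitor $\tilde\rho$.
\end{proof}

\section{The Linearized Operator}\label{sec:lin}

Given a compact set of solutions, we choose $R$ so large that $U\le|\lambda|/2$ outside $B_R$ for all of them. Let $X$ be the space of continuous functions on $\overline{B_R}$ that are axisymmetric and even in $z$. For $u\in X$ we extend $f(u)$ by zero, and we extend $\ell$ beyond $M$ by its tangent line. Define
$$
\cF(u,\lambda,\kappa,\ell)=\Big(u-Gf(u)-\kappa^2J_\ell[f(u)]-\lambda,\ \int f(u)\,dx-M\Big)\in X\times\real .
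$$
Near the given compact set, $G\rho+\kappa^2J+\lambda$ stays negative outside $B_R$. So the zeros of $\cF$ there correspond exactly to the solutions, through $\rho=f(u)$.

\begin{lemma}\label{lem:fred}
$\cF$ is $C^1$, and $\cA=\partial\cF/\partial(u,\lambda)$ is Fredholm of index zero. The functionals that annihilate the range of $\cA$ are
\begin{equation}\label{coker}
(\phi,b)\mapsto\int f'(u)\,w\,\phi\,dx-\mu b,\qquad (w,\mu)\in\ker\cA .
\end{equation}
\end{lemma}

\begin{proof}
With $\rho=f(u)$ and $g=f'(u)w$ we have
\begin{equation}\label{A}
\cA(w,\mu)=\Big(w-Gg+\kappa^2\int_r^\infty L'(m_\rho)\,m_g\,s^{-3}ds-\mu,\ \int g\,dx\Big).
\end{equation}
Here $|m_g(s)|\le C\|w\|_\infty\min(s^2,1)$ and $|L'(m_\rho(s))|\le C\min(s^2,1)^{\nu-1}$. Dominated convergence shows that $\cF$ is $C^1$. The Arzel\`a--Ascoli theorem shows that $\cA$ is a compact perturbation of the identity.

Write the first component of \eqref{A} as $w-Bg-\mu$. The form
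$$
\int\tilde g\,Bg\,dx=\int\tilde g\,Gg\,dx-\kappa^2\int_0^\infty L'(m_\rho)\,m_g\,m_{\tilde g}\,s^{-3}ds
$$
is symmetric. Therefore each functional \eqref{coker} annihilates the range. If such a functional is zero, then $g=0$ and $\mu=0$, so $w=Bg+\mu=0$. Since the index is zero, there are no other annihilators.
\end{proof}

A solution is nondegenerate if $\cA$ is invertible. This does not depend on $R$, since $w=Bg+\mu$ extends any null vector to $\real^3$.

\section{The Edge of the Star}\label{sec:edge}

For a solution we let $I=\{r>0\ |\ u(r,0)>0\}$. By Lemma \ref{lem:basic}, this is the open set of radii at which the column density is positive. The following lemma holds for every $\ell$. It requires no regularity of the surface of the star.

\begin{lemma}\label{lem:edge}
Let $u_0$ and $u_1$ belong to two solutions with the same $\ell$ and $\kappa$.
\begin{enumerate}[(a)]
\item Suppose that for all $r>0$,
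$$
\int f(u_0)\,dz=\int f(u_1)\,dz,\qquad \int f'(u_0)\,dz=\int f'(u_1)\,dz .
$$
Then $u_0=u_1$.
\item Let $w$ be continuous, axisymmetric and even in $z$, with $-\Delta w=4\pi f'(u_0)w$ in $\real^3$. Suppose that for all $r\in I$,
$$
\int f'(u_0)\,w\,dz=\int f''(u_0)\,w\,dz=0 .
$$
Then $w=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat both cases together. In case (a) let $w=u_1-u_0$, and note that the two solutions have the same $I$ and the same $J$. In case (b) put $u_1=u_0$. With $u_\theta=(1-\theta)u_0+\theta u_1$, define
$$
V=\int_0^1f'(u_\theta)\,d\theta,\qquad \widehat V=\int_0^1f''(u_\theta)\,d\theta .
$$
In both cases $-\Delta w=4\pi Vw$, and
\begin{equation}\label{two}
\int Vw\,dz=\int\widehat Vw\,dz=0\qquad\text{for }r\in I .
\end{equation}
Suppose that $w\not\equiv0$. Let $r_e=\sup I$. All limits below are taken along a sequence of radii $r\in I$ that tends to $r_e$, and we pass to subsequences freely. Put $\xi=r_e-r$.

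\medskip\noindent{\it Step 1: the weights.}
Let $a_i=u_i(r,0)>0$. Since $u_i(r_e,0)=0$, we have $a_i\le C\xi$. By \eqref{mono}, the numbers $A_i=-\frac12\partial_z^2u_i(r_e,0)$ are positive. As functions of $\tau$,
$$
a_i^{-1}u_i(r,\sqrt{a_i}\,\tau)\to1-A_i\tau^2\quad\text{in }C^1_{loc}(\real),
$$
and they decrease in $|\tau|$. Therefore
$$
\int f(u_i)\,dz\sim c_n\,a_i^{n+1/2}A_i^{-1/2},\qquad\int f'(u_i)\,dz\sim c_n'\,a_i^{n-1/2}A_i^{-1/2},
$$
with positive constants that depend only on $n$. In case (a) we conclude that $a_1/a_0\to1$ and $A_1=A_0$. In case (b) this is trivial. Set $Z=\sqrt{a_0/A_0}$, so that
\begin{equation}\label{Zxi}
Z^2\le C\xi .
\end{equation}
Then $a_0^{-1}u_\theta(r,Z\tau)\to1-\tau^2$ in $C^1_{loc}$, uniformly in $\theta$. The zeros of the limit are simple and $n>1$. Hence
\begin{equation}\label{weights}
\begin{aligned}
a_0^{1-n}V(r,Z\tau)&\to n(1-\tau^2)^{n-1}1_{|\tau|<1},\\
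a_0^{2-n}\widehat V(r,Z\tau)&\to n(n-1)(1-\tau^2)^{n-2}1_{|\tau|<1}
\end{aligned}
\end{equation}
in $L^1(\real)$, with supports eventually in $[-2,2]$.

\medskip\noindent{\it Step 2: expansion of $w$.}
The function $W=\sqrt r\,w$ satisfies
$$
W_{rr}+W_{zz}=-\Big(4\pi V+\frac1{4r^2}\Big)W
$$
in the half plane $r>0$, and the coefficient is locally bounded. By the theorem of Hartman and Wintner \cite{HW}, a nontrivial solution of such an equation is asymptotic at each point to a nonzero homogeneous harmonic polynomial. Let $k\ge0$ be its degree at $(r_e,0)$, and let $\zeta=\xi+iz$. Then $W_{rr}+W_{zz}=O(|\zeta|^k)$.

Write $W$ near this point as a harmonic function plus a logarithmic potential, and subtract from the kernel its Taylor polynomial of degree $k+1$. This shows that $W$ is a harmonic polynomial of degree at most $k+1$, up to an error $O(|\zeta|^{k+2}\log(1/|\zeta|))$. Since $W$ is even in $z$,
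\begin{equation}\label{expand}
W=b\operatorname{Re}\zeta^k+b'\operatorname{Re}\zeta^{k+1}+O(|\zeta|^{k+3/2}),\qquad b\ne0 .
\end{equation}
Note that \eqref{two} also holds with $W$ in place of $w$.

\medskip\noindent{\it Step 3: the leading term.}
Let $(\xi,Z)/|\xi+iZ|\to(\cos\vartheta,\sin\vartheta)$. Define the real numbers
$$
P_j=\int_{-1}^1(\cos\vartheta+i\tau\sin\vartheta)^j(1-\tau^2)^{n-1}d\tau,
$$
and define $Q_j$ in the same way with the exponent $n-2$ in place of $n-1$. We divide \eqref{expand} by $|\xi+iZ|^k$ and use \eqref{two} and \eqref{weights}. This gives $P_k=Q_k=0$. In particular $k\ge1$. An integration by parts yields
$$
2(n-1)(Q_k-P_k)=(k+1)P_k-k\cos\vartheta\,P_{k-1} ,
$$
so that $\cos\vartheta\,P_{k-1}=0$. By Laplace's integral formula, $P_j$ is a positive multiple of the Gegenbauer polynomial $C_j^{(n)}(\cos\vartheta)$. Consecutive orthogonal polynomials have no common zero. Thus $\cos\vartheta=0$, which means that $\xi=o(Z)$. The equation $P_k=0$ now forces $k$ to be odd.

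\medskip\noindent{\it Step 4: the next term.}
By \eqref{Zxi} we may assume that $Z^2/\xi\to\varrho\in[0,\infty)$. Since $k$ is odd and $\xi=o(Z)$, \eqref{expand} gives
$$
\frac{W(r,Z\tau)}{\xi Z^{k-1}}\to(-1)^{(k-1)/2}\,\tau^{k-1}(kb-b'\varrho\,\tau^2)
$$
uniformly on $[-2,2]$. The error term contributes $O(Z^{5/2}/\xi)$, which tends to zero by \eqref{Zxi}. By \eqref{two} and \eqref{weights}, the limit is orthogonal to both $1$ and $\tau^2$ with respect to the weight $(1-\tau^2)^{n-2}$. Hence
$$
\int_{-1}^1\tau^{k-1}(kb-b'\varrho\,\tau^2)^2(1-\tau^2)^{n-2}\,d\tau=0 .
$$
This is impossible, because $k-1$ is even and $b\ne0$.
\end{proof}

We call $\ell$ {\it rough} if it is not of class $C^{1,\beta}$ on any interval. Rough functions are dense in $\cL$ by Baire's theorem, since a bound for the $\beta$-H\"older seminorm of $\ell'$ on a given interval defines a closed set with empty interior. Adding a smooth function preserves roughness. For rough $\ell$, the second integral condition in Lemma \ref{lem:edge} follows from the first.

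\begin{lemma}\label{lem:rough}
Let $\ell$ be rough and $\kappa>0$. Then Lemma \ref{lem:edge}(a) holds without the hypothesis on $\int f'(u_i)\,dz$, and Lemma \ref{lem:edge}(b) holds without the hypothesis on $\int f''(u_0)w\,dz$.
\end{lemma}

\begin{proof}
In the two cases we define respectively
\begin{align*}
\Theta(r,c)&=\int\big[f(U_1(r,z)+\lambda_1+c)-f(U_0(r,z)+\lambda_0+c)\big]\,dz,\\
\Theta(r,c)&=\int f'(U_0(r,z)+\lambda_0+c)\,w(r,z)\,dz .
\end{align*}
The remaining hypothesis says that $\Theta(r,\kappa^2J(r))=0$ on $I$. Fix $r_0\in I$. We claim that $\Theta$ is $C^{2,\beta}$ near $(r_0,\kappa^2J(r_0))$, and that $\Theta_c$ is obtained by differentiating under the integral sign.

Consider the second case; the first is the same with $f$ in place of $f'$ and $1$ in place of $w$. The Schauder estimates give $w\in C^{2,\beta}$ away from the axis. Split the integral by a smooth cutoff in $z$. Near $z=0$ the argument of $f'$ is positive, so that $f'$ is smooth there and this part is $C^{2,\beta}$. Away from $z=0$ we have $\partial_zU_0\neq0$ by \eqref{mono}. Taking $v=U_0+\lambda_0+c$ as the variable of integration, we bring the other part to the form
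$$
\int f'(v)\,\Gamma(r,v-c)\,dv .
$$
Here $\Gamma$ is the cutoff times $2w/|\partial_zU_0|$, expressed in the new variables. It is $C^{2,\beta}$ because $U_0\in C^{3,\beta}$. This proves the regularity, and an integration by parts in $v$ gives the formula for $\Theta_c$.

Suppose that $\Theta_c(r_0,\kappa^2J(r_0))\ne0$. By the implicit function theorem, $J$ is $C^{2,\beta}$ near $r_0$. Then $L(m_\rho(r))=r^3J'(r)$ is $C^{1,\beta}$. But $m_\rho$ is a $C^{2,\beta}$ diffeomorphism near $r_0$, so $\ell$ is $C^{1,\beta}$ on an interval. This contradicts roughness. Therefore $\Theta_c(r,\kappa^2J(r))=0$ on $I$, which is the omitted hypothesis. Outside $I$ all the integrals vanish.
\end{proof}

\begin{prop}\label{prop:key}
Let $\ell$ be rough and $\kappa>0$.
\begin{enumerate}[(a)]
\item Two solutions with this $\kappa$ and with the same function $m_\rho$ are equal.
\item At any solution with this $\kappa$, the range of $\cA$ and finitely many of the vectors $\frac{\partial\cF}{\partial\ell}(m^i)$, $i=0,1,2,\dots$, span $X\times\real$.
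\end{enumerate}
\end{prop}

\begin{proof}
Part (a) is contained in Lemma \ref{lem:rough}. For (b), recall that the range of $\cA$ is closed and has finite codimension. So it suffices to show that a functional \eqref{coker} which annihilates all these vectors is zero. With $g=f'(u)w$, such a functional satisfies
$$
\int_0^\infty\psi(m_\rho(s))\,m_\rho(s)^\nu\,m_g(s)\,s^{-3}\,ds=0
$$
for every polynomial $\psi$. Thus the image of the finite signed measure $m_\rho^\nu m_gs^{-3}ds$ under the map $m_\rho$ is zero. A value that $m_\rho$ takes at a point of $I$ is taken nowhere else. Hence $m_g=0$ on $I$, and by differentiation $\int g\,dz=0$ on $I$. For $r\notin I$, $r>0$, the function $g$ vanishes. So $m_g\equiv0$.

Now \eqref{A} reduces to $w=Gg+\mu$. Thus $w$ extends to a solution of $-\Delta w=4\pi f'(u)w$ in $\real^3$. Lemma \ref{lem:rough} gives $w=0$, and then $\mu=0$.
\end{proof}

\section{Uniqueness of the Minimizer}\label{sec:unique}

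Let $e(\ell,\kappa)$ be the minimum of $E$. It is concave in $\ell$, being an infimum of affine functions.

\begin{lemma}\label{lem:concave}
Let $\gamma>\frac43$ and $\kappa>0$. Suppose that $t\mapsto e(\ell+tm^i,\kappa)$ is differentiable at $t=0$ for every integer $i\ge0$. Then all minimizers have the same function $m_\rho$.
\end{lemma}

\begin{proof}
For a minimizer $\rho$ we have $e(\ell+tm^i,\kappa)\le e(\ell,\kappa)+t\kappa^2T_{m^i}(\rho)$ for small $t$ of both signs. So $\kappa^2T_{m^i}(\rho)$ equals the derivative. Thus the integrable function $m^\nu r_\rho(m)^{-2}$ on $(0,M)$ has the same moments for all minimizers. These moments determine $r_\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique} for $\gamma<2$]
Call $(\ell,\kappa)$ {\it good} if the minimizer is unique and nondegenerate. Near a good pair all minimizers are close to the given one, by Lemmas \ref{lem:compact} and \ref{lem:min}. The implicit function theorem shows that the good pairs form an open set, on which the minimizer is a $C^1$ function of $(\ell,\kappa)$.

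Let $\ell_0\in\cL$ be rough and let $\varepsilon>0$ be small. Give the compact space $\mathcal Q=[-\varepsilon,\varepsilon]^{\{0,1,2,\dots\}}$ the product of the uniform probability measures, and put
$$
\ell_t=\ell_0+\sum_{i\ge0}t_i\frac{m^i}{i!},\qquad t\in\mathcal Q .
$$
Each $\ell_t$ is a rough element of $\cL$. We claim that $(\ell_t,\kappa)$ is good for almost every $(t,\kappa)$.

First we prove uniqueness. If $\kappa$ and all the coordinates except $t_i$ are fixed, then $e$ is concave in $t_i$, hence differentiable outside a countable set. By Fubini's theorem, Lemma \ref{lem:concave} applies for almost every $(t,\kappa)$. Proposition \ref{prop:key}(a) then shows that the minimizer is unique.

Next we prove nondegeneracy. The minimizers for $t\in\mathcal Q$ and $\frac1N\le\kappa\le N$ form a compact set. By Proposition \ref{prop:key}(b), there is a $d$ such that the derivative of $\cF$ in the variables $(u,\lambda,t_0,\dots,t_{d-1})$ is surjective at every point of this set. Fix the remaining coordinates of $t$. Near the minimizers, the zeros of $\cF$ form a $C^1$ manifold of dimension $d+1$. Project it to $(\kappa,t_0,\dots,t_{d-1})\in\real^{d+1}$. The kernel of the differential of the projection is $\ker\cA$. By Sard's theorem for $C^1$ maps between manifolds of equal dimension, the critical values form a null set. Another use of Fubini's theorem proves the claim.

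Since rough functions are dense, so are good pairs. The problem depends only on the product $\kappa^2\ell$. This gives (b), and hence (a).

For (c), let $\mathcal U_N$ be the set of $\ell$ for which the compact set
$$
\{\kappa\in[1/N,N]\ |\ (\ell,\kappa)\text{ is not good}\}
$$
has measure less than $1/N$. The set $\mathcal U_N$ is open because the set of good pairs is open. It is dense by the claim. Every $\ell\in\bigcap_N\mathcal U_N$ has the property in (c).
\end{proof}

It remains to prove (a) for $\gamma\ge2$. Here Proposition \ref{prop:key} can be replaced by a convexity argument. We apply, on each vertical line, the interpolation that Delgadino, Yan and Yao \cite{DYY} introduced for radial steady states of aggregation-diffusion equations. The convexity computation below is theirs.

\begin{lemma}\label{lem:stiff}
Let $\gamma\ge2$. Two minimizers with the same function $m_\rho$ are equal.
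\end{lemma}

\begin{proof}
Fix a vertical line on which $\rho_0$ and $\rho_1$ have the same integral $\sigma>0$. For $0<s<\sigma$ define $h_i(s)$ by $\int\min(\rho_i,h_i(s))\,dz=s$. Then $h_i$ is increasing and convex, $h_i(0)=0$, and $1/h_i'(s)$ is the length of $\{\rho_i>h_i(s)\}$ for almost every $s$. Let $h_\theta=(1-\theta)h_0+\theta h_1$ and
$$
\rho_\theta(z)=\int_0^\sigma h_\theta'(s)\,1_{\{2|z|h_\theta'(s)<1\}}\,ds .
$$
For $\theta=0,1$ this is the given density. We have $\int\rho_\theta\,dz=\sigma$, so $T_\ell(\rho_\theta)$ is constant. Also $\int\rho_\theta^\gamma\,dz=\gamma\int_0^\sigma h_\theta^{\gamma-1}ds$ is convex in $\theta$.

For $a>0$, let $\Pi_a(\xi,\eta)$ be the probability that $|Y-Y'|<a$, where $Y$ and $Y'$ are independent and uniform on centered intervals of lengths $1/\xi$ and $1/\eta$. It equals $1$ if $2a\ge\frac1\xi+\frac1\eta$, and it equals $2a\min(\xi,\eta)$ if $2a\le|\frac1\xi-\frac1\eta|$. In between,
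$$
\Pi_a=1-\frac{(\xi+\eta-2a\xi\eta)^2}{4\xi\eta}.
$$
These pieces join in a $C^1$ fashion. In the middle region the Hessian has negative diagonal entries, and its determinant is
$$
\tfrac1{16}\big[4\xi^{-2}\eta^{-2}-(4a^2-\xi^{-2}-\eta^{-2})^2\big]>0 .
$$
So $\Pi_a$ is concave, and strictly concave in the middle region.

Between two distinct vertical lines, the kernel $1/|x-y|$ is a superposition of the functions $1_{\{|x_3-y_3|<a\}}$, with a weight that is positive for all $a>0$. Hence $\int\rho_\theta G\rho_\theta$ is a superposition, with positive weights, of the functions $\Pi_a$ evaluated at pairs of values of $h'_\theta$. If $\rho_0\ne\rho_1$, it is therefore strictly concave in $\theta$. Then $E(\rho_{1/2})<E(\rho_0)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}(a) for $\gamma\ge2$]
The concave function $e(\cdot,\kappa)$ is bounded below by the minimal non-rotating energy, so it is continuous on $\cL$. By Mazur's theorem, a continuous concave function on an open convex subset of a separable Banach space is G\^ateaux differentiable on a residual set. There Lemmas \ref{lem:concave} and \ref{lem:stiff} apply.
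\end{proof}

\section{The Global Curve}\label{sec:curve}

In this section $\frac32\le n<5$, $n\ne3$ and $\nu=2$. We use two facts from \cite{SW2}. There is exactly one solution with $\kappa=0$ and mass $M$ (Lemma 2.1 and the proof of Lemma 5.1 there), and it is nondegenerate (Lemma 4.3 there). We also use the following form of Sard's theorem, due to Bates \cite{Ba}.

\begin{theorem}\label{thm:bates}
The critical values of a $C^{1,1}$ map from an open subset of $\real^{d+1}$ to $\real^d$ form a set of measure zero.
\end{theorem}

Let $\cG_N$ be the set of $\ell\in\cL$ such that $\partial\cF/\partial(u,\lambda,\kappa)$ is surjective at every point of $\cS_N(\ell)$.

\begin{lemma}\label{lem:GN}
$\cG_N$ is open and dense in $\cL$.
\end{lemma}

\begin{proof}
Openness follows from Lemma \ref{lem:compact}. To prove density, let $\ell_0$ be rough. We use Proposition \ref{prop:key}(b) for $\kappa>0$, nondegeneracy for $\kappa=0$, and Lemma \ref{lem:compact}. They provide a number $d$ and a neighborhood of $\ell_0$ with the following property. For $\ell$ in that neighborhood, the range of $\cA$ and the vectors $\frac{\partial\cF}{\partial\ell}(m^i)$, $i<d$, span $X\times\real$ at every point of $\cS_N(\ell)$.

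Choose a polynomial $\ell_1$ close to $\ell_0$. Let $\ell=\ell_1+\sum_{i<d}t_im^i$, with $t$ in a small closed ball of $\real^d$. Near the compact union of the sets $\cS_N(\ell)$, the zeros $(u,\lambda,\kappa,t)$ of $\cF$ form a $C^1$ manifold $\cZ$ of dimension $d+1$.

We claim that $\cZ$ is $C^{1,1}$. Let $u_0$ and $u_1$ belong to two nearby points of $\cZ$. By \eqref{mono}, each convex combination $u_\theta$ satisfies $-\partial_zu_\theta\ge cz$ for $z\ge0$. So if $u_\theta>0$ exactly for $|z|<Z$ on some vertical line, then $u_\theta\ge\frac c2(Z^2-z^2)$ there. For $\frac32\le n<2$ this gives
$$
\int f''(u_\theta)\,dz\le CZ^{2n-3}\le C .
$$
For $n\ge2$ the integral is obviously bounded. Therefore
\begin{equation}\label{lip}
\sup_r\int|f'(u_1)-f'(u_0)|\,dz\le C\|u_1-u_0\|_\infty .
\end{equation}
For $g$ supported in $B_R$, both $\|Gg\|_\infty$ and $|m_g(s)|/\min(s^2,1)$ are bounded by $C\sup_r\int|g|\,dz$. Moreover $L$ is now a polynomial. So \eqref{A} and \eqref{lip} show that $\cA$ is locally Lipschitz on $\cZ$ in the operator norm. The same is true of $\partial_\kappa\cF$ and $\partial_t\cF$. The formula for the derivative of an implicit function proves the claim.

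By Theorem \ref{thm:bates}, the projection of $\cZ$ to the variable $t$ has regular values arbitrarily close to $0$. For such a value, $\partial\cF/\partial(u,\lambda,\kappa)$ is surjective on $\cS_N(\ell)$. Thus $\ell_0$ is in the closure of $\cG_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Let $\ell\in\bigcap_N\cG_N$. At every solution, $\partial\cF/\partial(u,\lambda,\kappa)$ is surjective and has index one. So $\cS(\ell)$ is a one-dimensional $C^1$ manifold. Near the non-rotating star it is a graph over $\kappa\ge0$, and this star is its only boundary point.

A connected metrizable one-dimensional manifold with exactly one boundary point is a half line. This component is closed in $\cS(\ell)$, so it meets each $\cS_N(\ell)$ in a compact set. Hence the curve leaves every $\cS_N(\ell)$ for good, which is the second assertion.

Finally, the tangent to the curve spans the kernel of $\partial\cF/\partial(u,\lambda,\kappa)$. Thus $\cA$ has a nontrivial kernel exactly when the $\kappa$ component of the tangent vanishes.
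\end{proof}

\section{Prescribed Angular Velocity}\label{sec:omega}

The main theorem of \cite{SW2} concerns a prescribed angular velocity $\kappa\omega(r)$ that decays at infinity. We take
$$
\omega^2(r)=(1+r^2)^{-2}\ell(r),\qquad\inf\ell>0,
$$
with $\ell$ in the Banach space of bounded $C^1$ functions on $[0,\infty)$ with bounded derivative. These laws satisfy the hypotheses of \cite{SW2}. Solutions are defined by \eqref{main} with
$$
J_\ell(r)=-\int_r^\infty s\,\omega^2(s)\,ds .
$$

\begin{theorem}\label{thm:omega}
Let $\frac65<\gamma\le\frac53$, $\gamma\ne\frac43$. For a residual set of such $\ell$, all the conclusions of Theorem \ref{thm:curve} hold. In particular, the part $\kappa\ge0$ of the connected set $\cK$ of \cite{SW2} is a simple $C^1$ curve.
\end{theorem}

\begin{proof}
We go through the places where the form of $J$ was used. Lemmas \ref{lem:basic} and \ref{lem:compact} need only that $J$ is $C^2$ and strictly increasing, with $-Cr^{-2}\le J\le0$. Since $J$ no longer depends on $\rho$, the term containing $L'$ disappears from \eqref{A}. Lemma \ref{lem:edge} is unchanged. In Lemma \ref{lem:rough}, if $J$ is $C^{2,\beta}$ on an interval then $\ell$ is $C^{1,\beta}$ there, because $J'=r\omega^2$.

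In Proposition \ref{prop:key}(b) we replace the monomials by functions $\psi\in C_c^\infty(0,\infty)$. An annihilating functional then satisfies $\int s(1+s^2)^{-2}\psi\,m_g\,ds=0$ for all $\psi$, so again $m_g\equiv0$. In Lemma \ref{lem:GN} we may take $\ell_1=\ell_0$, since polynomials were needed only for the term containing $L'$. The proof of Theorem \ref{thm:curve} now applies.

The set $\cK$ is connected, is symmetric under $\kappa\mapsto-\kappa$, contains the non-rotating star, and has unbounded densities or supports. So its part $\kappa\ge0$ is the whole half line.
\end{proof}

\section{Failure of Uniqueness}\label{sec:fail}

In this section we prove Theorem \ref{thm:nonunique}. Thus $1<n<3$ and $\nu=2$. The scaling $\rho\mapsto a^n\rho(a^{(n-1)/2}x)$, with a corresponding change of $L$, reduces the theorem to the case $M=1$.Let $L_0(m)=m^2$. Choose a smooth function $L_1\le L_0$, with $L_1'>0$ on $(0,1]$, such that
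$$
L_1(m)=m^2\ \text{ near }m=0\text{ and on }[\tfrac12,1],\qquad\int_0^{1/4}L_1\,dm<4^{-5}.
$$
For $0\le\theta\le1$ put $L_\theta=(1-\theta)L_0+\theta L_1$ and $q_\theta=(\int_0^1L_\theta\,dm)^{-1}$. Then
\begin{equation}\label{qtheta}
3\le q_\theta\le\tfrac{24}7<4 .
\end{equation}

To a density $\rho$ we attach the nonincreasing function
$$
q^\rho(m)=\frac{\kappa^2}{b\,r_\rho(m)},\qquad\text{where }b=\frac{3-n}{2\pi}\log\kappa .
$$
For any nonincreasing $q\ge0$ on $(0,1)$ with $mq\in L^2$, let $I_i$ be the maximal intervals on which $q$ is constant, and let $\mu_i=|I_i|$. Define
$$
\cE_\theta(q)=\frac12\int_0^1L_\theta\,q^2\,dm-\sum_i\mu_i^2\,q|_{I_i}.
$$
Each interval represents a thin ring of mass $\mu_i$. The sum is the integral of $\min(q(m),q(m'))$ over the set $\{q(m)=q(m')\}$, so it is at most $2\int mq\,dm$.

\begin{lemma}\label{lem:limit}
Let $\rho_j$ be a minimizer for $L_{\theta_j}$ and $\kappa_j$, where $\theta_j\to\theta$ and $\kappa_j\to\infty$. Along a subsequence, $mq^{\rho_j}\to mq$ in $L^1(0,1)$, where $q$ is nonincreasing and $mq\in L^2$. Moreover $\cE_\theta(q)\le\cE_\theta(\tilde q)$ for every positive nonincreasing $\tilde q$ with finitely many values.
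\end{lemma}

\begin{proof}
Let $d$ be the distance between $(r,z)$ and $(r',z')$ in the meridian plane. The average of $1/|x-y|$ over rotations is
$$
\bar G=\frac1{2\pi}\int_{-\pi}^\pi\big(d^2+4rr'\sin^2(\varphi/2)\big)^{-1/2}d\varphi .
$$
For $0<\eta<\frac12$ it satisfies
\begin{equation}\label{ring}
\begin{aligned}
|\pi r\bar G-\log(r/d)|&\le C\eta\log(r/d)+C&&\text{if }d<\eta r,\\
\bar G&\le C_\eta/\max(r,r')&&\text{if }d\ge\eta r .
\end{aligned}
\end{equation}

\noindent{\it Upper bound.} Given $\tilde q$, spread each mass $\mu_i$ uniformly over a solid torus with radii $R_i=\kappa^2/(b\,\tilde q|_{I_i})$ and $R_i^{(n-1)/2}$. Its internal energy is $O(1/R_i)=O(b/\kappa^2)$. By \eqref{ring}, its gravitational self-energy is $-(1+o(1))\,b\mu_i^2/R_i$. The interactions between different tori are negative. Hence
\begin{equation}\label{upper}
\limsup_j\ \kappa_j^2b_j^{-2}E(\rho_j)\le\cE_\theta(\tilde q).
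\end{equation}

\noindent{\it Lower bound.} We estimate $\frac12\int\rho G\rho$ by \eqref{ring}, writing $r=r_\rho(m)$ and $r'=r_\rho(m')$. The terms without a logarithm contribute at most
$$
C_\eta\iint\frac{dm\,dm'}{\max(r,r')}\le2C_\eta\|m/r\|_{L^2}.
$$
With $a=\min(r,r^{(n-1)/2})$ we have
$$
\log(r/d)\le\tfrac{3-n}2\log_+r+\log_+(a/d).
$$
For fixed $x$, the integral of $\log_+^{n+1}(a/d)$ over $y$ is at most $Cra^2\le Cr^n$. So by the inequalities of H\"older and Young, the term $\log_+(a/d)$ contributes at most
$$
C\|\rho\|_{L^\gamma}\int_0^1r^{-\frac1{n+1}}dm\le C\|\rho\|_{L^\gamma}\|m/r\|_{L^2}^{\frac1{n+1}}\le\frac n{n+1}\int\rho^\gamma\,dx+C\|m/r\|_{L^2}.
$$
In the remaining term we use $r^{-1}\log_+r\le2(r^{-1}+\kappa^{-2})\log\kappa$. Writing $q=q^\rho(m)$ and $q'=q^\rho(m')$, we obtain
\begin{multline}\label{lower}
\frac{\kappa^2}{b^2}E(\rho)\ge\frac12\int L_\theta q^2\,dm-(1+C\eta)\iint_{|q-q'|\le\eta q'}\min(q,q')\,dm\,dm'\\
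-\frac{C_\eta}b\big(1+\|mq\|_{L^2}\big).
\end{multline}
Since $E(\rho_j)<0$ and $L_\theta\ge cm^2$, the functions $mq^{\rho_j}$ are bounded in $L^2$. By monotonicity, $q^{\rho_j}\le Cm^{-3/2}$. Helly's theorem gives a subsequence that converges pointwise, and dominated convergence gives $mq^{\rho_j}\to mq$ in $L^1$.

The integrand of the double integral in \eqref{lower} is at most $C\max(m,m')^{-3/2}$, which is integrable. We apply Fatou's lemma to both integrals and then let $\eta\to0$. The result is $\cE_\theta(q)\le\liminf\kappa_j^2b_j^{-2}E(\rho_j)$. Together with \eqref{upper} this proves the lemma.
\end{proof}

The best constant function is $q\equiv q_\theta$, for which $-2\cE_\theta=q_\theta$. In general, maximizing over the value of $q$ on each interval gives
\begin{equation}\label{sum}
-2\cE_\theta(q)\le\sum_i\frac{\mu_i^4}{\int_{I_i}L_\theta\,dm}.
\end{equation}
If $I_i$ has endpoints $s<t$ and $L_\theta=m^2$ on it, then its term in this sum is
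\begin{equation}\label{term}
\frac{3\mu_i^3}{s^2+st+t^2}\le3\mu_i ,
\end{equation}
with equality only if $s=0$. We set
$$
\delta_\theta(q)=\int_0^1m\,|q-q_\theta|\,dm .
$$
The next lemma says that the single ring is isolated among the states that are at least as good.

\begin{lemma}\label{lem:gap}
There is $\delta_*>0$ such that, for all $\theta\in[0,1]$, the conditions $-2\cE_\theta(q)\ge q_\theta$ and $\delta_\theta(q)\le\delta_*$ imply $q\equiv q_\theta$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of pairs $(\theta,q)$ with $q$ nonconstant, $-2\cE_\theta(q)\ge q_\theta$ and $\delta_\theta(q)\to0$. By convexity, $\int L_\theta q^2\ge q_\theta-o(1)$. Therefore
$$
q_\theta-o(1)\le\sum_i\mu_i^2\,q|_{I_i}\le q_\theta\sum_i\mu_i^2+2\delta_\theta(q).
$$
Since $\sum\mu_i\le1$, one of the intervals has endpoints $s$ and $1-s'$ with $0<s+s'\to0$. As $L_\theta(0)=0$ and $L_\theta(1)=1$, its term in \eqref{sum} is
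$$
q_\theta\,(1-4s-4s'+q_\theta s')+o(s+s').
$$
By \eqref{term}, the intervals inside $(0,s)$ contribute at most $3s$, and those inside $(1-s',1)$ contribute $O(s'^3)$. Thus
$$
0\le-2\cE_\theta(q)-q_\theta\le(3-4q_\theta)s+q_\theta(q_\theta-4)s'+o(s+s').
$$
This contradicts \eqref{qtheta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonunique}]
Let $q$ be any limit given by Lemma \ref{lem:limit}. Then $-2\cE_\theta(q)\ge q_\theta$, so $\delta_\theta(q)\ne\delta_*$ by Lemma \ref{lem:gap}.

If $\theta=0$, then \eqref{sum} and \eqref{term} force $q$ to be constant, so $\delta_0(q)=0$. If $\theta=1$, we choose $\tilde q$ to be the best constant on $(0,\frac14)$ and a very small constant on $(\frac14,1)$. By the choice of $L_1$ this gives $-2\cE_1(q)>4>q_1$. So $q$ is not constant, and $\delta_1(q)>\delta_*$.

Consequently the following holds for all sufficiently large $\kappa$. No minimizer has $\delta_\theta(q^\rho)=\delta_*$. All minimizers for $\theta=0$ have $\delta_0(q^\rho)<\delta_*$, and all minimizers for $\theta=1$ have $\delta_1(q^\rho)>\delta_*$.

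Fix such a $\kappa$. Let $\Theta_-$ be the set of $\theta$ that admit a minimizer with $\delta_\theta(q^\rho)\le\delta_*$, and define $\Theta_+$ by the opposite inequality. Along a convergent sequence of minimizers, $1/r_\rho(m)$ converges almost everywhere and is bounded by $Cm^{-1/2}$. So both sets are closed, by Lemmas \ref{lem:compact} and \ref{lem:min}. They are nonempty and cover $[0,1]$, so they have a common point $\theta$. For $L=L_\theta$ there is one minimizer with $\delta_\theta(q^\rho)<\delta_*$ and another with $\delta_\theta(q^\rho)>\delta_*$.
\end{proof}

\end{document}
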